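\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Aut}{Aut}

\title{Proper actions on $L^p$ spaces for Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Kac--Moody group over a finite field acts properly by affine isometries on an $L^p$-space if and only if its diagram has no affine subdiagram with at least three vertices. For every diagram, we construct an action of the complete group on an $L^p$-space which is as close to being proper as an action on a uniformly convex Banach space can be.
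\end{abstract}

\maketitle

\section*{Introduction}

A group with Kazhdan's property (T) fixes a point whenever it acts by isometries on a Hilbert space. On $L^p$-spaces with $p$ large, Kazhdan groups behave in two opposite ways. The group $Sp(n,1)$ acts properly on such a space \cite{Pan,CTV}, and by a theorem of G.~Yu \cite{Yu} so does every hyperbolic group (see also \cite{Bou,AL}). Simple groups of higher rank and their lattices keep their fixed points for every finite $p$ \cite{BFGM}, and over non-Archimedean fields they have fixed points on all uniformly convex spaces \cite{La,Li,dlS}. I.~Chatterji and F.~Dahmani \cite{CD} extended Yu's theorem to relatively hyperbolic groups, where the higher rank phenomena are confined to isolated peripheral subgroups. One would like to know where the dividing line lies for Kazhdan groups whose flats are not isolated.

Kac--Moody groups over finite fields are a natural place to ask this. They include higher rank arithmetic groups, lattices in products of hyperbolic buildings, and many groups in between. Many have property (T) \cite{DJ}, and most are simple modulo their centre \cite{CR}. Their buildings usually contain overlapping products and are then not relatively hyperbolic \cite{Cap}. We answer the question for this whole class.

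Throughout, $\Lambda$ is the split, simply connected Kac--Moody group over $\F_q$ attached to a generalized Cartan matrix $(a_{st})_{s,t\in S}$. Its Weyl group is $(W,S)$, its positive building is $X$, and $G$ is the closure of the image of $\Lambda$ in $\Aut(X)$. Actions on Banach spaces are always continuous and by affine isometries.

\begin{thm}\label{main}
There is an absolute constant $C$ such that the following are equivalent.
\begin{enumerate}
\item The diagram of $\Lambda$ has no subdiagram of irreducible affine type with at least three vertices.
\item For every $p\geq C\log(q|S|)$, both $\Lambda$ and $G$ act properly on an $L^p$-space.
\item One of $\Lambda$ and $G$ acts properly on a uniformly convex Banach space.
\end{enumerate}
\end{thm}

When affine subdiagrams are present, we can say exactly how much properness is left. Call $K\subseteq S$ \emph{flat} if each irreducible component of $W_K$ is finite, or affine of rank at least $3$. The \emph{coned-off length} $\hat\ell(w)$ of $w\in W$ is the least $m$ such that $w\in W_{K_1}\cdots W_{K_m}$ with all $K_i$ flat. For $g\in G$ in the Bruhat cell of $w$, put $\hat\ell(g)=\hat\ell(w)$.

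\begin{thm}\label{coned}
For every $p\geq C\log(q|S|)$, there are an action of $G$ on an $L^p$-space and constants $\varepsilon,k>0$ such that
$$\|g\cdot 0\|^p\geq \varepsilon\,\hat\ell(g)-k\qquad\text{for all } g\in G.$$
Conversely, every action of $G$ on a uniformly convex Banach space satisfies $\|g\cdot 0\|\leq k(\hat\ell(g)+1)$ for some $k$.
\end{thm}

Thus a subset of $G$ that is bounded in this one action is bounded in every action on a uniformly convex space. Over large fields we also get a statement for each exponent separately.

\begin{thm}\label{local}
There is an absolute constant $q_0$ such that, if $q\geq q_0|S|$ and $1<p<\infty$, then $G$ acts properly on an $L^p$-space if and only if each of its minimal non-compact standard parabolic subgroups does.
\end{thm}

Parts of Theorem \ref{main} come from earlier work. The implication from (3) to (1), like the second half of Theorem \ref{coned}, follows from theorems of V.~Lafforgue, B.~Liao and M.~de la Salle \cite{La,Li,dlS}. The new content is the construction of the actions. If $W$ is hyperbolic then so is $X$, and the methods of \cite{Yu,Bou} apply. If $W$ is right-angled then $X$ is cubical, and walls give a proper action on a Hilbert space, as they do for Coxeter groups \cite{BJS}. Property (T) may also fail over very small fields, see \cite{CLT}. For fixed point theorems on sufficiently thick buildings and on exotic $\widetilde A_2$-buildings, see \cite{Opp} and \cite{LSW}.

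Neither walls nor the hyperbolic constructions can work in general. Walls are excluded by property (T). The hyperbolic constructions give a cocycle $b$ with values in a multiple of $\ell^p(X)$. If $H_1$ and $H_2$ are commuting closed subgroups and $H_1$ is not amenable, the identity $b(h_2)-h_1b(h_2)=b(h_1)-h_2b(h_1)$ forces such a cocycle to be bounded on $H_2$.

Here is the strategy. The minimal subsets $J\subseteq S$ that are not flat generate infinite dihedral groups or lattices of real hyperbolic spaces, and the residues $X_J$ of these types can be treated with the flow of \cite{CD}. We would like to project $X$ onto them. When $W$ is right-angled, erasing the letters outside $J$ is a homomorphism $W\to W_J$. A relation $sts=tst$ ruins this, since erasing $t$ turns it into $s^2=s$. But $s^2=s$ does hold in the Demazure monoid of $W$, and this monoid describes \emph{generic} galleries in a very thick building. So one may hope for a random projection.

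The negative unipotent subgroup of $\Lambda$ provides one. It is classical that this subgroup is a lattice in $G$ when $q$ is large \cite{Re1,CG}, and that it retracts onto the corresponding subgroup of each Levi factor \cite{Re2}. The retraction folds $X$ onto $X_J$, and precomposing with a random element of $G$ gives a random folding with invariant law. The folding collapses many galleries, so the main point is to show that a given long gallery stays long with definite probability. Its image is a random walk of the kind attached to Hecke algebras in \cite{DR}, driven by a word that may be very far from reduced. We prove that this walk climbs in the Bruhat order at a rate that is uniform over all words.

The simplest examples are the following.

\begin{cor}\label{examples}
Take a finite connected graph with vertex set $S$, where $|S|\geq 3$. Let $a_{st}a_{ts}=3$ if $s$ and $t$ are adjacent, and $a_{st}=0$ for the other pairs $s\neq t$. If $q>1764^{|S|}$, then $\Lambda/Z(\Lambda)$ is an infinite, finitely presented, simple Kazhdan group that acts properly on an $L^p$-space.
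\end{cor}

If the graph is a long path, then $W$ is generated by a chain of infinite subgroups, each commuting with the next, so it is not relatively hyperbolic. The method has a limitation: it uses the root groups of $\Lambda$ in an essential way. It does not treat arbitrary locally finite buildings, or other groups with overlapping products such as mapping class groups.

\section{Working in Kac--Moody buildings}

We write $\ell$ for the word length of $(W,S)$ and $\leq$ for the Bruhat order. We use \cite{BB,Hum} for Coxeter groups and \cite{AB} for buildings. The orders $m_{st}$ of the products $st$, for $s\neq t$, lie in $\{2,3,4,6,\infty\}$.

\subsection{Critical subsets}

\begin{defi}
A subset $K\subseteq S$ is \emph{spherical} if $W_K$ is finite, and \emph{Euclidean} if $W_K$ is irreducible affine and $|K|\geq 3$. A subset $J$ is \emph{critical} if it is not flat but all its proper subsets are flat.
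\end{defi}

Subsets of flat sets are flat. Condition (1) of Theorem \ref{main} says that every flat set is spherical, and in that case $\hat\ell$ and $\ell$ are bi-Lipschitz equivalent.

\begin{lemma}\label{critical}
Let $J$ be critical. Either $W_J$ is infinite dihedral, or $3\leq |J|\leq 10$ and $W_J$ is the reflection group of a simplex of finite volume in a real hyperbolic space. In particular, only finitely many Coxeter systems occur as $(W_J,J)$, over all generalized Cartan matrices.
\end{lemma}

\begin{proof}
By minimality $J$ is irreducible. Suppose that $|J|\geq3$. The cosine form of $J$ takes a negative value on some vector $x$, and it is positive semidefinite on each coordinate hyperplane. It is non-degenerate, because otherwise adding a vector of the radical to $x$ would move $x$ into a coordinate hyperplane. So $W_J$ is a hyperbolic Coxeter group in the sense of \cite[\S6.8]{Hum}, and these have rank at most $10$ \cite[\S6.9]{Hum}. There are finitely many possible labels.
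\end{proof}

For $J$ critical and $u\in W_J$, let $|u|_J$ be the least $m$ such that $u\in W_{K_1}\cdots W_{K_m}$ with all $K_i\subsetneq J$. The group $W_J$ is hyperbolic relative to its cusp subgroups, which are the infinite $W_K$ with $K\subsetneq J$ (there may be none). The distance $\hat d$ of the coned-off Cayley graph satisfies
\begin{equation}\label{compare}
|u|_J\leq \hat d(1,u)\leq k\,|u|_J
\end{equation}
for some constant $k$.

\begin{lemma}\label{long}
Let $J$ be critical.
\begin{enumerate}
\item If $u'\leq u$ in $W_J$, then $|u'|_J\leq|u|_J$.
\item There is $\varepsilon>0$ such that, for every $r\geq0$, some $u\in W_J$ has $\ell(u)\leq r$ and $|u|_J\geq\varepsilon r-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $u$ as a concatenation of $m$ words in proper subsets of $J$. Deleting letters gives a reduced word for $u$, and deleting more gives a word for $u'$.

(2) An element of infinite order that is not parabolic acts loxodromically on the coned-off graph \cite{Os}. Take its powers and use \eqref{compare}.
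\end{proof}

\begin{defi}
For a word $\mathbf w$ in $S$ and a non-empty $J\subseteq S$, let $N_J(\mathbf w)$ be the largest number of disjoint segments of consecutive letters of $\mathbf w$, each of which contains every letter of $J$.
\end{defi}

\begin{lemma}\label{blocks}
If the word $\mathbf w$ represents $w$, then
$$\sum_{J\ \mathrm{critical}}N_J(\mathbf w)\geq \frac{\hat\ell(w)-1}{2}.$$
\end{lemma}

\begin{proof}
Read $\mathbf w$ from the left, and cut each time the set of letters read since the last cut ceases to be flat. This gives $m$ segments and a remainder whose set of letters is flat. Each segment is a word in a flat set followed by one letter, so $\hat\ell(w)\leq 2m+1$. Each segment contains all the letters of some critical set.
\end{proof}

\subsection{The groups}

Let $\Phi$ be the set of real roots, $\alpha_s$ the simple roots, and $\Phi_J=W_J\{\alpha_s\mid s\in J\}$. The group $\Lambda$ is generated by a finite torus $T$ and by root groups $U_\alpha$ of order $q$, for $\alpha\in\Phi$ \cite{Ti}. Let $B_+$ and $B_-$ be its two standard Borel subgroups, so that $B_+\cap B_-=T$. We put
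$$\Gamma=\langle U_\alpha\mid\alpha<0\rangle,\qquad \Lambda_J=\langle U_\alpha\mid\alpha\in\Phi_J\rangle,\qquad \Gamma_J=\langle U_\alpha\mid\alpha\in\Phi_J,\ \alpha<0\rangle .$$

We view $X=\Lambda/B_+$ as a set of chambers, with base chamber $c$, standard apartment $Wc$ and Weyl distance $\delta:X\times X\to W$. Each panel has $q+1$ chambers, and $\Lambda$ is transitive on the pairs at a given Weyl distance. Let $X_J=\Lambda_Jc$ be the $J$-residue of $c$. The stabilizer $B$ of $c$ in $G$ is compact and open. The \emph{standard parabolic subgroup} $P_J=BW_JB$ is the stabilizer of $X_J$ in $G$, and it is compact exactly when $J$ is spherical. The group $G$ is generated by compact subgroups, so it is unimodular.

We need three facts. The first two hold for every group with a twin root datum \cite[Chapter 8]{AB}. The third is the Levi decomposition \cite[\S6.2]{Re2}, which for Kac--Moody groups holds for all $J$, spherical or not.

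\begin{enumerate}
\item[(F1)] The group $U_{w\alpha_s}$ fixes $wc$ and acts simply transitively on the other chambers of the $s$-panel of $wc$.
\item[(F2)] One has $X=\bigsqcup_{w\in W}\Gamma wc$. The stabilizer of $wc$ in $\Gamma$ has order $q^{\ell(w)}$, and it is generated by the $U_\alpha$ with $\alpha<0$ and $w^{-1}\alpha>0$. The same holds for $X_J$, $W_J$ and $\Gamma_J$.
\item[(F3)] There is a homomorphism $\pi_J:\Gamma\to\Gamma_J$ which, for $\alpha<0$, is the identity on $U_\alpha$ if $\alpha\in\Phi_J$ and is trivial on $U_\alpha$ otherwise.
\end{enumerate}

By (F2), $\Gamma$ embeds in $G$ as a discrete subgroup. If $B$ has Haar measure $1$, the image of $\{g\mid gc\in\Gamma wc\}$ in $\Gamma\backslash G$ has measure $q^{-\ell(w)}$. So $\Gamma$ is a lattice when $q>|S|$. In that case $\PP$ denotes the $G$-invariant probability measure on $\Gamma\backslash G$.

\section{The random folding onto a residue}

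In this section $J$ is a fixed non-empty subset of $S$.

\subsection{The folding}

Let $V$ be the set of elements $v\in W$ that have minimal length in their coset $W_Jv$. Every $w\in W$ is uniquely a product $w=\bar wv$ with $\bar w\in W_J$ and $v\in V$, and $\ell(w)=\ell(\bar w)+\ell(v)$. By Deodhar's lemma, if $v\in V$ and $s\in S$, then either $vs\in V$, or $vs=tv$ for some $t\in J$.

\begin{defi}
For a chamber $x=\gamma wc$, with $\gamma\in\Gamma$ and $w=\bar wv$, put
$$\rho(x)=\pi_J(\gamma)\,\bar wc\in X_J,\qquad \tau(x)=v\in V.$$
We call $\rho$ the \emph{folding} of $X$ onto $X_J$.
\end{defi}

We must check that $\rho(x)$ does not depend on $\gamma$. By (F2) and (F3), $\pi_J$ maps the stabilizer of $wc$ to the group generated by the $U_\alpha$ with $\alpha\in\Phi_J$, $\alpha<0$ and $v^{-1}\bar w^{-1}\alpha>0$. The element $v^{-1}$ preserves the signs of the roots of $\Phi_J$. Hence these roots satisfy $\bar w^{-1}\alpha>0$, and $U_\alpha$ fixes $\bar wc$. By construction,
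$$\rho(\gamma x)=\pi_J(\gamma)\rho(x)\quad\text{and}\quad\tau(\gamma x)=\tau(x)\qquad\text{for }\gamma\in\Gamma .$$

\begin{lemma}\label{panel}
Let $\sigma$ be the $s$-panel of a chamber $x$, and let $v=\tau(x)$.
\begin{enumerate}
\item If $vs=tv$ with $t\in J$, then $\tau$ is constant on $\sigma$, and $\rho$ maps $\sigma$ bijectively onto a $t$-panel.
\item If $vs\in V$, then $\rho$ is constant on $\sigma$. On $\sigma$, the map $\tau$ takes the longer of the values $v$, $vs$ once, and the shorter $q$ times.
\end{enumerate}
In particular $\rho$ does not increase gallery distances.
\end{lemma}

\begin{proof}
After translating by $\Gamma$, we may assume that $\sigma$ contains $wc$ and $wsc$, with $\ell(ws)<\ell(w)$. The root $\alpha=w\alpha_s$ is negative, and $\sigma=\{wc\}\cup U_\alpha wsc$ by (F1). So $x$ lies in $\Gamma wc$ or in $\Gamma wsc$.

In case (1), both $w$ and $ws$ lie in $W_Jv$, and $\overline{ws}=\bar wt$. Since $\ell(vs)>\ell(v)$ and $vsv^{-1}=t$, we have $v\alpha_s=\alpha_t$. Thus $\alpha=\bar w\alpha_t$ lies in $\Phi_J$, and $\pi_J$ is the identity on $U_\alpha$. So $\rho$ maps $\sigma$ onto $\{\bar wc\}\cup U_{\bar w\alpha_t}\bar wtc$, which is a $t$-panel by (F1).

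In case (2), we have $\overline{ws}=\bar w$, and the cosets $W_Jw$ and $W_Jws$ are distinct, with minimal elements $v$ and $vs$ in some order. Hence $wsw^{-1}\notin W_J$, so $\alpha\notin\Phi_J$ and $\pi_J$ kills $U_\alpha$. Both assertions follow.
\end{proof}

\subsection{The image of a gallery}

\begin{defi}
Let $\mathbf t$ be a word in $J$, not necessarily reduced. The \emph{walk along $\mathbf t$} is the Markov chain on $W_J$ that makes one step for each letter $t$ of $\mathbf t$, as follows. From $y$, it moves to $yt$ if $yt>y$. If $yt<y$, it moves to $yt$ with probability $1/q$ and stays at $y$ otherwise.
\end{defi}

This is how the Weyl distance from a fixed chamber evolves when one moves to a uniformly chosen other chamber of the current $t$-panel.

Assume $q>|S|$. Fix a minimal gallery $c=c_0,c_1,\dots,c_n$, of type $\mathbf w=s_1\cdots s_n$. For $g\in G$ put
$$v_i=\tau(gc_i),\qquad u_i=\delta\big(\rho(gc),\rho(gc_i)\big).$$
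These depend only on $\Gamma g$, so they are random variables on $(\Gamma\backslash G,\PP)$. Call the index $i$ \emph{active} if $v_{i-1}s_iv_{i-1}^{-1}\in J$. Let $\mathbf t$ be the word formed by the letters $v_{i-1}s_iv_{i-1}^{-1}$ at the active indices, in order.

\begin{prop}\label{markov}
Conditionally on the sequence $(v_0,\dots,v_n)$, the element $u_n$ is distributed as the endpoint of the walk along $\mathbf t$ started at $1$. Moreover, for each $i$,
$$\PP(v_i\neq1)\leq\frac{|S|}{q-|S|}.$$
\end{prop}

\begin{proof}
The law of $\Gamma g$ does not change if we multiply $g$ on the right by an independent Haar-random element of $B$. The group $B$ is transitive on the $q^n$ galleries of reduced type $\mathbf w$ that start at $c$. We may therefore generate the gallery $x_i=gc_i$ by first choosing $x_0$, and then choosing each $x_i$ uniformly among the $q$ other chambers of the $s_i$-panel of $x_{i-1}$.

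By Lemma \ref{panel}, the pairs $(v_i,u_i)$ then form a Markov chain. At an active index, $v$ does not change and $u$ makes one step of the walk, for the letter $v_{i-1}s_iv_{i-1}^{-1}$. At any other index, $u$ does not change and $v$ moves with probabilities that depend only on $v_{i-1}$ and $s_i$. So the probability of a trajectory is the probability of $(v_0,\dots,v_n)$ multiplied by the probability of the corresponding trajectory of the walk along $\mathbf t$. This is the first assertion.

By invariance of $\PP$, each $v_i$ has the law of $v_0$. The probability that $gc\in\Gamma\bar wvc$ is proportional to $q^{-\ell(\bar w)}q^{-\ell(v)}$. Hence $\PP(v_0=v)=q^{-\ell(v)}\PP(v_0=1)$, and $\PP(v_0\neq1)\leq\sum_{j\geq1}(|S|/q)^j$.
\end{proof}

\subsection{The walk climbs in the Bruhat order}

This subsection concerns an arbitrary Coxeter system $(W_J,J)$. The difficulty is that $\mathbf t$ may spend an arbitrarily long time in a proper subset of $J$. The walk then makes many downward steps, however large $q$ is, and a union bound is of no use. We measure instead how much repair work those steps leave behind.

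For $s\in J$, let $x*s$ be the larger of $x$ and $xs$. Iterating defines the \emph{Demazure product} $x*\mathbf a$ for a word $\mathbf a$. By the lifting property of the Bruhat order \cite[Proposition 2.2.7]{BB}, $x\leq y$ implies $x*\mathbf a\leq y*\mathbf a$.

\begin{defi}
The \emph{defect} $\Delta(x,u)$ is the least length of a word $\mathbf a$ in $J$ such that $x*\mathbf a\geq u$.
\end{defi}

We have $\Delta(x,u)\leq\ell(u)$, and $\Delta(x,u)=0$ if and only if $x\geq u$. By monotonicity,
\begin{equation}\label{triangle}
\Delta(y,u)\leq\Delta(y,x)+\Delta(x,u).
\end{equation}

\begin{prop}\label{drift}
For all $r\geq1$ and $0<\eta\leq1$ there is $q(r,\eta)$ with the following property. Let $q\geq q(r,\eta)$ and $1\leq|J|\leq r$. Let $\mathbf t$ be any word in $J$, and let $Y$ be the endpoint of the walk along $\mathbf t$ started at $x$. Then, for every $u\in W_J$,
$$\E\big[2^{\Delta(Y,u)}\big]\leq 1+\eta+2\Big(\frac34\Big)^{N_J(\mathbf t)}\big(2^{\Delta(x,u)}-1\big).$$
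\end{prop}

\begin{proof}
We argue by induction on $r$. Put $\epsilon=\eta/50$. We require $q\geq1/\epsilon$, and also $q\geq q(r-1,\epsilon)$ if $r>1$. Write $\phi(y)=2^{\Delta(y,u)}$. In each step below, $x$ is an arbitrary starting point and $Y$ is the endpoint of the walk along the word considered.

\smallskip
\emph{Step 1. If the word is a single letter, or omits some letter of $J$, then}
\begin{equation}\label{stay}
\E\big[2^{\Delta(Y,x)}\big]\leq1+\epsilon,\qquad\text{and hence}\qquad\E[\phi(Y)]\leq(1+\epsilon)\phi(x).
\end{equation}
The second inequality follows from the first by \eqref{triangle}. For a single letter $s$, we have $Y=x*s\geq x$ with probability at least $1-1/q$, and otherwise $Y*s=x$, so that $\Delta(Y,x)=1$. This gives \eqref{stay}.

The empty word is trivial. Consider a non-empty word in $K\subsetneq J$. Write $x=x'x''$, with $x''\in W_K$ and $x'$ minimal in $xW_K$. Left multiplication by $x'$ on $W_K$ adds $\ell(x')$ to all lengths. It therefore preserves the Bruhat order, and commutes with the steps of the walk and with $*\,s$ for $s\in K$. So $Y=x'Y''$, where $Y''$ is the endpoint of the walk in $W_K$ started at $x''$, and $\Delta(Y,x)$ is at most the defect $\Delta(Y'',x'')$ computed in $W_K$. Now apply the induction hypothesis in $W_K$, with $x''$ as both starting point and target.

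\smallskip
\emph{Step 2.} Call a word a \emph{block} if it contains every letter of $J$ and no proper prefix of it does. \emph{For a block,}
\begin{equation}\label{gain}
\E[\phi(Y)-1]\leq\tfrac34(\phi(x)-1)+3\epsilon .
\end{equation}
A block is a word omitting some letter, followed by that letter. If $\phi(x)=1$, two applications of \eqref{stay} give $\E[\phi(Y)]\leq(1+\epsilon)^2\leq1+3\epsilon$.

Suppose now that $\phi(x)\geq2$. Let $s$ be the first letter of a word realizing $\Delta(x,u)$, so that $\phi(x*s)\leq\phi(x)/2$. Write the block as $\mathbf a\,s\,\mathbf a'$, where $\mathbf a$ omits $s$. Let $Y_1$ and $Y_2$ be the positions after $\mathbf a$ and after $\mathbf a\,s$, and put $L=\Delta(Y_1,x)$. Since $\Delta(Y_2,Y_1)\leq1$, we always have $\phi(Y_2)\leq2^{L+1}\phi(x)$. We distinguish three events.
\begin{itemize}
\item If $L=0$ and $Y_2=Y_1*s$, then $Y_2\geq x*s$, so $\phi(Y_2)\leq\phi(x)/2$.
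\item The event that $L=0$ and $Y_2\neq Y_1*s$ has probability at most $\epsilon$. It contributes at most $2\epsilon\phi(x)$ to $\E[\phi(Y_2)]$.
\item By \eqref{stay}, $\E[2^L\mathbf 1_{L\geq1}]\leq2\,\E[2^L-1]\leq2\epsilon$. So the event $L\geq1$ contributes at most $4\epsilon\phi(x)$.
\end{itemize}
Thus $\E[\phi(Y_2)]\leq(\frac12+6\epsilon)\phi(x)$. The word $\mathbf a'$ is empty, or is a word omitting a letter followed by a single letter. By \eqref{stay} again, and since $\epsilon\leq1/50$,
$$\E[\phi(Y)]\leq(1+\epsilon)^2(\tfrac12+6\epsilon)\phi(x)\leq\tfrac34\phi(x).$$
This implies \eqref{gain}.

\smallskip
\emph{Step 3.} Cutting from the left, we write $\mathbf t$ as $N=N_J(\mathbf t)$ blocks followed by a word that omits a letter. By \eqref{gain} and the Markov property, the expectation of $\phi-1$ after the blocks is at most $(3/4)^N(\phi(x)-1)+12\epsilon$. Applying \eqref{stay} to the remainder gives
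$$\E[\phi(Y)]\leq(1+\epsilon)\big(1+12\epsilon+(3/4)^N(\phi(x)-1)\big)\leq1+\eta+2(3/4)^N(\phi(x)-1).\qedhere$$
\end{proof}

\subsection{Long galleries stay long}

From now on we put $q_0=\max\{41,\,q(10,1/4)\}$. This is an absolute constant.

\begin{prop}\label{key}
Assume $q\geq q_0|S|$ and $|J|\leq10$. Let $x\in X$, and let $\mathbf w$ be a reduced word for $\delta(c,x)$. If $u\in W_J$ satisfies $N_J(\mathbf w)\geq6\ell(u)+16$, then
$$\PP\Big(\delta\big(\rho(gc),\rho(gx)\big)\geq u\Big)\geq\frac14 .$$
\end{prop}

\begin{proof}
We use the notation of Proposition \ref{markov}, for the gallery of type $\mathbf w$ from $c$ to $x$. Take $N=N_J(\mathbf w)$ disjoint segments of $\mathbf w$ that contain every letter of $J$, and in each of them mark one occurrence of each letter of $J$. Call a segment \emph{good} if $v_{i-1}=1$ at each of its marked indices $i$. Those indices are then active, with letter $s_i$. So a good segment gives a segment of $\mathbf t$ that contains every letter of $J$.

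We have $\PP(v_i\neq1)\leq1/40$, so each segment fails to be good with probability at most $1/4$. By Markov's inequality, with probability at least $1/2$, at least half of the segments are good. On this event $N_J(\mathbf t)\geq3\ell(u)+8$.

The event depends only on $(v_0,\dots,v_n)$. Condition on a sequence for which it holds. By Propositions \ref{markov} and \ref{drift}, the conditional probability that $u_n\not\geq u$ is at most
$$\E\big[2^{\Delta(u_n,u)}-1\ \big|\ v_0,\dots,v_n\big]\leq\frac14+2\Big(\frac34\Big)^{8}\Big(\frac{27}{32}\Big)^{\ell(u)}\leq\frac12 .\qedhere$$
\end{proof}

\section{An action that is proper for the coned-off length}

Call an action on an $L^p$-space \emph{positive} if its linear part is by lattice automorphisms. We keep track of this property because it is used for small fields.

\subsection{Inducing along the folding}

Suppose that $P_J$ acts on an $L^p$-space $E$. The compact group $B$ has a fixed point, which we take as the origin. The formula $\beta(hc)=h\cdot0$ defines a $P_J$-equivariant map $\beta:X_J\to E$. Since $P_J$ is transitive on the pairs of chambers of $X_J$ at a given Weyl distance, there is a function $\psi$ on $W_J$ with
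$$\|\beta(x)-\beta(y)\|=\psi(\delta(x,y)).$$
We call $\psi$ the \emph{profile} of the action.

\begin{prop}\label{induce}
Assume $q\geq q_0|S|$ and $1\leq|J|\leq10$. If $P_J$ acts on an $L^p$-space with profile $\psi$, then $G$ acts on an $L^p$-space so that $B$ fixes $0$ and the following holds. For every $h\in G$, every reduced word $\mathbf w$ for $\delta(c,hc)$ and every $u\in W_J$ with $N_J(\mathbf w)\geq6\ell(u)+16$,
$$\|h\cdot0\|^p\geq\frac14\,\inf\{\psi(u')^p\mid u'\in W_J,\ u'\geq u\}.$$
If the action of $P_J$ is positive, so is that of $G$.
\end{prop}

\begin{proof}
This is the usual induction from a lattice (see for instance \cite{BFGM}), with a base point supplied by the folding. Put $F_0(g)=\beta(\rho(gc))$. Then $F_0(\gamma g)=\pi_J(\gamma)\cdot F_0(g)$ for $\gamma\in\Gamma$. Let $\mathcal E$ be the set of classes of measurable maps $F:G\to E$ that have this same equivariance and satisfy
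$$\int_{\Gamma\backslash G}\|F-F_0\|^p\,d\PP<\infty .$$
If $D$ is a Borel fundamental domain for $\Gamma$, the map $F\mapsto(F-F_0)|_D$ identifies $\mathcal E$ with the $L^p$-space $L^p(D;E)$, and $F_0$ with the origin.

Let $G$ act by $(h\cdot F)(g)=F(gh)$. We have
$$\|h\cdot F_0-F_0\|^p=\int_{\Gamma\backslash G}\psi\big(\delta(\rho(gc),\rho(ghc))\big)^p\,d\PP(g).$$
This is finite because $\rho$ does not increase gallery distances. So $G$ preserves $\mathcal E$ and acts on it by affine isometries. The open subgroup $B$ fixes $F_0$, and the linear part is an induced representation, so the action is continuous. It is positive if the action of $P_J$ is. The lower bound follows from Proposition \ref{key}.
\end{proof}

\subsection{Critical residues}

We use the following output of the flow of Chatterji and Dahmani, which extends that of Alvarez and Lafforgue \cite{AL}.

\begin{thm}[\cite{CD}]\label{masks}
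Let $H$ be a finitely generated relatively hyperbolic group, with word length $\ell$ and coned-off distance $\hat d$. There are a map $f:H\to\R^m$ and constants $\lambda\in(0,1)$ and $k>0$ such that, for every $u\in H$:
\begin{enumerate}
\item $\|f(u)-f(us)\|_1\leq k\lambda^{\ell(u)}$ for every generator $s$;
\item $\|f(a^{-1}u)-f(a^{-1})\|_1=2$ for at least $\frac12\hat d(1,u)-k$ elements $a\in H$.
\end{enumerate}
\end{thm}

In the notation of \cite{CD}, $f(u)$ is the mask $\mu_u(1)$. It is a probability measure on a fixed finite set, by Proposition 2.4 there. Assertion (1) is Proposition 2.11 together with Proposition 1.6. Assertion (2) is Proposition 2.12 together with the equivariance of Proposition 2.5. For the infinite dihedral group one can simply take $f(1)=0$, and $f(u)=\pm1$ according to the first letter of $u$.

By Lemma \ref{critical}, one absolute constant $\lambda$ works for all the groups $W_J$ with $J$ critical. We pass from $W_J$ to $X_J$ through retractions onto an apartment, as is done for weighted cohomology in \cite{Dy}.

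\begin{prop}\label{residue}
Let $J$ be critical, and let $p\geq1$ satisfy $10q\lambda^p<1$. Then $P_J$ has a positive action on an $\ell^p$-space whose profile satisfies $\psi(u)^p\geq\varepsilon|u|_J-k$, for some $\varepsilon,k>0$.
\end{prop}

\begin{proof}
Take $f:W_J\to\R^m$ as in Theorem \ref{masks}, and give $\R^m$ its $\ell^p$-norm. For $x\in X_J$, define $f_x:X_J\to\R^m$ by $f_x(a)=f(\delta(a,x))$. The group $P_J$ acts on functions by permuting $X_J$, and $hf_x=f_{hx}$.

Let $x$ and $y$ be $s$-adjacent. If $\delta(a,x)=u$, then $\delta(a,y)\in\{u,us\}$. At most $(10q)^j$ chambers of $X_J$ lie at gallery distance $j$ from $x$. Therefore
$$\|f_x-f_y\|_p^p\leq k^p\sum_{j\geq0}(10q\lambda^p)^j<\infty .$$
So $P_J$ preserves the affine space $f_c+\ell^p(X_J;\R^m)$, in which we take $f_c$ as the origin. The action is continuous and positive.

To bound $\psi(u)=\|f_{uc}-f_c\|_p$ from below, keep only the chambers $ac$ with $a\in W_J$. At such a chamber the difference is $f(a^{-1}u)-f(a^{-1})$. By Theorem \ref{masks}(2) and \eqref{compare}, we get $\psi(u)^p\geq(2/m)^p(\frac12|u|_J-k)$.
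\end{proof}

\begin{prop}\label{large}
Assume $q\geq q_0|S|$, and let $p\geq1$ satisfy $10q\lambda^p<1$. Then $G$ has a positive action on an $L^p$-space in which $B$ fixes $0$ and $\|h\cdot0\|^p\geq\varepsilon\hat\ell(h)-k$, for some $\varepsilon,k>0$.
\end{prop}

\begin{proof}
For each critical $J$, apply Proposition \ref{induce} to the action of Proposition \ref{residue}. Let $\mathbf w$ be a reduced word for $\delta(c,hc)$. If $N_J(\mathbf w)\geq16$, choose $u$ by Lemma \ref{long}(2), with $r=(N_J(\mathbf w)-16)/6$. By Lemma \ref{long}(1), every $u'\geq u$ in $W_J$ has $|u'|_J\geq|u|_J$. So in the action attached to $J$,
$$\|h\cdot0\|^p\geq\varepsilon_JN_J(\mathbf w)-k_J$$
for constants $\varepsilon_J,k_J>0$. After increasing $k_J$, this also holds when $N_J(\mathbf w)<16$. Take the $\ell^p$-sum of these finitely many actions and apply Lemma \ref{blocks}.
\end{proof}

\subsection{Small fields}

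\begin{prop}\label{allq}
There is an absolute constant $C$ such that the first assertion of Theorem \ref{coned} holds for every $q$.
\end{prop}

\begin{proof}
Let $Q$ be the least power of $q$ with $Q\geq q_0|S|$, so that $Q\leq q_0q|S|$. Since $q|S|\geq2$, there is an absolute $C$ such that $p\geq C\log(q|S|)$ implies $p>1$ and $10Q\lambda^p<1$.

The inclusion $\F_q\subseteq\F_Q$ induces a homomorphism from $\Lambda$ to the Kac--Moody group of the same type over $\F_Q$. It maps each Bruhat cell into the cell with the same label \cite{Ti}. Proposition \ref{large}, applied over $\F_Q$, thus gives a positive action of $\Lambda$ on an $L^p$-space $E$, in which $B_+$ fixes $0$ and the required lower bound holds.

It remains to pass from $\Lambda$ to $G$. For a finite set $A\subseteq X$ containing $c$, let $\Lambda(A)$ be its pointwise stabilizer in $\Lambda$. Let $E_1$ be the set of points of $E$ fixed by some $\Lambda(A)$. This set is invariant under $\Lambda$. Each $\Lambda(A)$ fixes $0$, so it acts linearly and by lattice automorphisms. Hence $E_1$ is a vector sublattice of $E$, and its closure is an $L^p$-space \cite[Theorem 1.b.2]{LT}.

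Given $h\in G$ and a point $\xi$ fixed by $\Lambda(A)$, choose $h'\in\Lambda$ that agrees with $h$ on $A$, and put $h\cdot\xi=h'\cdot\xi$. This does not depend on the choices. It defines an action of $G$ on $E_1$ by affine isometries, with open stabilizers. The action extends to a continuous action on the closure. Since $h$ and $h'$ have the same Bruhat label, the lower bound is preserved.
\end{proof}

\section{Proper actions of Kac--Moody groups}

We first record the obstruction, which rests on two known results.

Let $K$ be Euclidean, and let $G_K$ be the closure of the image of $\Lambda_K$ in $\Aut(X_K)$. Then $G_K$ is the quotient by its finite centre of the group of points of a simply connected almost simple algebraic group, of rank $|K|-1\geq2$, over a non-Archimedean local field. This is the classical description of complete affine Kac--Moody groups. For an argument that covers all types and characteristics at once, note that $G_K$ is strongly transitive and topologically simple \cite{CR}, and apply \cite{Ci}.

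Next, such an algebraic group has a fixed point in each of its actions on a uniformly convex Banach space \cite{La,Li}. So does each of its lattices, by \cite[Theorem 1.4]{dlS} and the fact that strong Banach property (T) implies the fixed point property \cite{La}.

\begin{prop}\label{obstruction}
Let $K\subseteq S$ be Euclidean.
\begin{enumerate}
\item The group $\Gamma_K$ is infinite, and each of its actions on a uniformly convex Banach space has a fixed point.
\item Each action of $P_K$ on a uniformly convex Banach space has bounded orbits.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By (F2), $\Gamma_K$ is an infinite discrete subgroup of $G_K$, of covolume proportional to $\sum_{w\in W_K}q^{-\ell(w)}$. This sum is finite for every $q$, because $W_K$ has polynomial growth. So $\Gamma_K$ is a lattice in $G_K$, and the results above apply.

(2) Let $H$ be the closure of the image of $\Lambda_K$ in $G$. It acts properly on $X_K$, so restriction to $X_K$ maps it onto $G_K$ with compact kernel $M$. The fixed points of $M$ form a non-empty closed affine subspace. The group $G_K$ acts on this subspace, and so fixes a point of it. Thus $H$ has bounded orbits. Since $P_K=HB$ and $B$ is compact, so does $P_K$.
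\end{proof}

\begin{proof}[Proof of Theorem \ref{coned}]
The first assertion is Proposition \ref{allq}. For the second, let $G$ act on a uniformly convex space. The group $P_K$ has bounded orbits if $K$ is spherical, by compactness, and if $K$ is Euclidean, by Proposition \ref{obstruction}. If $K$ is flat, then $P_K$ is the product of the parabolic subgroups of its components. So there is $k$ with $\|h\cdot0\|\leq k$ for all flat $K$ and all $h\in P_K$. An element $g\in G$ is a product of at most $\hat\ell(g)+1$ such elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1). Then $\hat\ell(g)$ is comparable to the gallery distance from $c$ to $gc$. The group $G$ acts properly on $X$, so the action of Theorem \ref{coned} is proper.

The two Borel subgroups play symmetric roles, so the same construction applies to the negative building $\Lambda/B_-$. Let $\Lambda$ act on the $\ell^p$-sum of the two resulting spaces. A bound on $\|g\cdot0\|$ leaves finitely many possibilities for the pair $(gB_+,gB_-)$. Since $B_+\cap B_-$ is finite, it leaves finitely many possibilities for $g$. This proves (2).

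Condition (2) implies (3), since $L^p$-spaces are uniformly convex for $1<p<\infty$.

If (1) fails, there is a Euclidean subset $K$. The group $\Gamma_K$ is an infinite discrete subgroup of both $\Lambda$ and $G$, so Proposition \ref{obstruction}(1) excludes (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
A proper action of $G$ restricts to a proper action of each closed subgroup. Conversely, suppose that $P_J$ acts properly on an $L^p$-space for each minimal non-spherical $J$. Euclidean sets are minimal non-spherical, so by Proposition \ref{obstruction}(2) there are none. Hence the flat sets are the spherical ones, and the minimal non-spherical sets are the critical ones. In particular they have at most $10$ elements.

For each critical $J$, apply Proposition \ref{induce} to the given action, whose profile $\psi_J$ tends to infinity. Take the $\ell^p$-sum of the resulting actions of $G$. The infinite group $W_J$ has elements of every length $r$, and $u'\geq u$ implies $\ell(u')\geq\ell(u)$. So if a reduced word $\mathbf w$ for $\delta(c,hc)$ has $N_J(\mathbf w)\geq6r+16$, then
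$$\|h\cdot0\|^p\geq\frac14\inf\{\psi_J(u')^p\mid\ell(u')\geq r\}.$$
By Lemma \ref{blocks}, $\max_JN_J(\mathbf w)$ tends to infinity as $h$ leaves the compact subsets of $G$. So the action is proper.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
All the edges of the Coxeter diagram have label $6$, whereas every Euclidean diagram has an edge with label $3$ or $4$. So Theorem \ref{main} applies. The centre of $\Lambda$ acts trivially on both buildings, hence on the space constructed above. The Weyl group is irreducible, infinite, non-affine and $2$-spherical. Under these conditions, and for $q>1764^{|S|}$, the group $\Lambda/Z(\Lambda)$ is infinite, finitely presented, simple and Kazhdan by \cite{CR}.
\end{proof}

\end{document}
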